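\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathcal P}}

\begin{document}

\title{Stability of the oscillation index\\ under linear perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Suppose that $\Phi$ is a real analytic function on a neighborhood of the origin in $\R^n$, not identically zero, with $\Phi(0)=0$ and $\nabla\Phi(0)=0$. Let $\PP_k$ be the space of real polynomials of degree $\le k$ in $n$ variables. For $P\in\PP_k$ and a smooth function $\varphi$ of small support, set
$$
I(\lambda,P,\varphi)=\int e^{i\lambda(\Phi(x)-P(x))}\varphi(x)\,dx .
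$$

\begin{Definition}\label{Defbeta}
The {\bf oscillation index} $\beta=\beta(\Phi)$ is the supremum of the numbers $a$ for which there is a neighborhood $\Omega$ of the origin such that $I(\lambda,0,\varphi)=O(\lambda^{-a})$ as $\lambda\to+\infty$, for all $\varphi\in C_c^\infty(\Omega)$.

For $k\ge1$, the {\bf uniform index} $\beta_k=\beta_k(\Phi)$ is the supremum of the numbers $a$ for which there are a neighborhood $\Omega$ and $r>0$ such that
$$
\sup\{|I(\lambda,P,\varphi)| : P\in\PP_k,\ \|P\|\le r\}=O(\lambda^{-a})
$$
for all $\varphi\in C_c^\infty(\Omega)$. We set $h(\Phi)=1/\min\{\beta,1\}$.
\end{Definition}

We have $\beta\ge\beta_1\ge\beta_2\ge\cdots>0$. The first two numbers have a geometric meaning. Consider smooth densities on the graph of $\Phi$ in $\R^{n+1}$ which are supported near the origin. Then $\beta$ is the rate of decay of their Fourier transforms in the direction normal to the graph at the origin. Frequencies which stay away from that direction give phases without critical points, so $\beta_1$ is the rate of decay which holds uniformly in all directions.

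The asymptotics of a single integral can be studied by resolving the singularities of $\Phi$ \cite{AGV}. Applications usually require the uniform rate $\beta_1$. This leads to the following problem.

\vskip .2truein
\noindent{\bf Question} {\it Is $\beta_1=\beta$? If not, how much of the decay in the normal direction persists uniformly?}
\vskip .2truein

This is the case of linear perturbations in Arnold's problem on uniform estimates \cite{A}. Equality holds if $n\le2$. M\"uller \cite{M} records stability under linear perturbations as open in higher dimensions, and points out that the known counterexamples to Arnold's conjecture all use nonlinear perturbations. We review the earlier results in Section \ref{known}.

In this paper we show that equality fails, and we prove a lower bound for $\beta_1$ in terms of $\beta$ which does not deteriorate with the dimension. For $h\ge1$, let
\begin{equation}\label{eqH}
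H_n(h)=\max\left\{h,\ \max_{2\le m\le n+1}\left(h+\frac{2(m-h)}{m(m-1)}\right)\right\},
\end{equation}
where $m$ runs over integers.

\begin{Theorem}\label{Intro1}(Theorem \ref{Main})
Suppose that $\Phi$ is as above. Then $1/\beta_1\le H_n(h(\Phi))$.
\end{Theorem}

\begin{Corollary}\label{Intro2}(Corollary \ref{MainCor})
For every $n$ the following hold.
\begin{enumerate}
\item If $\beta\ge\frac23$, then $\beta_1\ge\frac12$.
\item If $\beta<1$, then $\displaystyle \beta_1\ge\beta-\frac{\beta^3}{2(1-\beta)}$.
\item If $\beta\le\frac1{n+1}$, then $\beta_1=\beta$.
\end{enumerate}
\end{Corollary}

Thus a small oscillation index is stable up to a cubic error. As statements valid in all dimensions, 1.\ is sharp, and so is the leading term of the error in 2.

\begin{Theorem}\label{Intro3}(Theorems \ref{Large} and \ref{Small})
\begin{enumerate}
\item Suppose that $A>0$ and $\varepsilon>0$. Then there is a polynomial $\Phi$ with $\beta_1<\frac12+\varepsilon$, such that $I(\lambda,P,\varphi)=O(\lambda^{-A})$ for every fixed $P\in\PP_1$ and every $\varphi\in C_c^\infty(\R^n)$.
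\item There is a sequence of polynomials along which $\beta\to0$ and
$$
\frac{\beta-\beta_1}{\beta^3}\longrightarrow\frac12 .
$$
\end{enumerate}
\end{Theorem}

To summarize, let $B(b)$ be the infimum of $\beta_1(\Phi)$ over all $\Phi$, in any number of variables, with $\beta(\Phi)\ge b$. Then
$$
B(b)=\frac12\ \text{ for all } b\ge\frac23,\qquad
\limsup_{b\to0}\frac{b-B(b)}{b^3}=\frac12 .
$$
We do not determine the exact value of $B(b)$ for a fixed $b<\frac23$.

The method also bounds the instability under nonlinear perturbations in terms of their degree alone.

\begin{Theorem}\label{Intro4}(Theorem \ref{Main})
For all $n$ and $k$ we have $1/\beta_k\le h(\Phi)+k$.
\end{Theorem}

The term $k$ cannot be replaced by a smaller constant (Example \ref{Sphere}).

\section{Stability in the previously known cases}\label{known}

Arnold \cite{A} conjectured that an oscillatory integral satisfies a uniform estimate, under all small perturbations of the phase, with the exponent of the unperturbed phase. Duistermaat \cite{D} proved this for simple singularities. Karpushkin \cite{K} proved it for analytic phases in two variables. Related stability theorems are proved by Phong, Stein and Sturm \cite{PSS}. For linear perturbations in two variables, Ikromov, Kempe and M\"uller \cite{IKM}, \cite{IM} treat all smooth phases of finite type.

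Varchenko \cite{V} disproved the conjecture in three variables. In his example a quadratic perturbation turns an isolated real zero of a polynomial into a small closed surface of zeros. The examples in Section \ref{sharp} all rely on this mechanism.

For linear perturbations in higher dimensions there are results under additional hypotheses. Bruna, Nagel and Wainger \cite{BNW} bound the Fourier transform on a convex hypersurface of finite type by the measure of caps. Greenblatt obtains sharp uniform estimates under conditions on the Newton polyhedron \cite{G1}, and for analytic phases whose exponent is small in terms of the dimension (see \cite{G2}). Part 3.\ of Corollary \ref{Intro2} is a statement of the latter kind, and we claim no novelty for it.

For an arbitrary $\Phi$ of multiplicity $\mu$, van der Corput's lemma gives $\beta_k\ge1/\mu$ (Chapter VIII of \cite{St}). The set $\{|\Phi|\le\delta\}$ contains a ball of radius comparable to $\delta^{1/\mu}$, so $\mu\le n\,h(\Phi)$ by Lemma \ref{Fejer} below. This gives $1/\beta_k\le n\,h(\Phi)$. Theorems \ref{Intro1} and \ref{Intro4} replace the factor $n$ by an additive term which is bounded independently of $n$.

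\section{An overview of the proof}

{\bf Step 1.} For exponents less than 1, uniform decay is equivalent, up to an arbitrarily small loss, to a uniform bound for the volume of the sets $\{|\Phi-P|\le\delta\}$. The harder implication follows from the stationary set estimate of Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}. This is done in Section \ref{volumes}.

\vskip .1truein
{\bf Step 2.} The volume is not a subanalytic function of $(P,\delta)$, but it is close enough to one that the curve selection lemma applies. If the uniform bound fails, it therefore fails at every point of an analytic arc $(P_s,\delta_s)$ tending to $(0,0)$. This is done in Section \ref{arcs}.

\vskip .1truein
{\bf Step 3.} We bound the average of the volume over a dyadic interval of $s$. Fix a point $x$. If some derivative of $P_s(x)$ with respect to $\log s$ is large, then $x$ stays in the moving set $\{|\Phi-P_s|\le\delta\}$ only for a short time. Such points are controlled by the volume of a sublevel set of $\Phi$ itself. The remaining points lie in a thin box, because the derivatives of $P_s$ are again affine functions, and a Vandermonde determinant shows that enough of them are independent. Balancing the two contributions gives (\ref{eqH}). This is done in Section \ref{averages}.

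\vskip .1truein
The use of a Vandermonde determinant to bound from below some derivative of a sum of distinct powers is a standard device (compare \cite{SW}). Here we also use it to measure the set of points where the first few derivatives are all small.

\section{Notations}

The Lebesgue measure of a set $E$ is denoted by $|E|$. $Q$ will denote a closed cube in $\R^n$, centered at the origin, with sides of length $\le1$ parallel to the axes. We take $\|P\|=\sup_Q|P|$; the choice of norm does not affect Definition \ref{Defbeta}. For a function $\Phi$ on $Q$, set
$$
V(P,\delta)=|\{x\in Q: |\Phi(x)-P(x)|\le\delta\}| .
$$
We write $X\lesssim Y$ if $X\le CY$ for a constant $C$ which depends only on the data that have been fixed, and $X\approx Y$ if $X\lesssim Y\lesssim X$.

By subanalytic we will mean globally subanalytic, that is, definable in the o-minimal structure $\R_{\rm an}$. A function which is analytic near $Q$ is subanalytic on $Q$. We use the following standard facts (\cite{BM}, \cite{DM}).
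\begin{enumerate}
\item[(S1)] The fibers of a subanalytic family of subsets of $\R$ are unions of a bounded number of points and intervals. The length of the fiber is a subanalytic function of the parameter, if the fibers are bounded.
\item[(S2)] If $y$ is in the closure of a subanalytic set $E$, then there is an arc $\gamma(s)$, analytic at $s=0$, with $\gamma(0)=y$ and $\gamma(s)\in E$ for small $s>0$.
\end{enumerate}
We also use two sublevel set estimates.
\begin{enumerate}
\item[(V1)] If $f$ is $C^j$ on an interval, $j\ge1$, and $|f^{(j)}|\ge A>0$ there, then $|\{|f|\le\delta\}|\le C_j(\delta/A)^{1/j}$ \cite{CCW}.
\item[(V2)] If $0\ne R\in\PP_k$, then $|\{x\in Q:|R(x)|\le\varepsilon\|R\|\}|\le C_{n,k}\,\varepsilon^{1/k}$ \cite{BG}.
\end{enumerate}

\section{Oscillatory integrals and volumes}\label{volumes}

The first lemma is well known (see \cite{CCW}, \cite{BGZZ}).

\begin{Lemma}\label{Fejer}
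Suppose that $0<a<1$. If $a<\beta$, then there is a cube $Q$ such that $V(0,\delta)\lesssim\delta^a$ for all $\delta>0$. If $a<\beta_k$, then there are a cube $Q$ and $r>0$ such that $V(P,\delta)\lesssim\delta^a$ for all $\delta>0$ and all $P\in\PP_k$ with $\|P\|\le r$.
\end{Lemma}

\begin{proof}
Choose $\varphi\ge0$ with small support, equal to 1 on a cube $Q$. For the polynomials $P$ in question, $|I(\lambda,P,\varphi)|\lesssim|\lambda|^{-a}$ for all real $\lambda\ne0$. The function
$$
\chi(y)=\int_{-1}^1(1-|v|)e^{ivy}\,dv=\left(\frac{\sin(y/2)}{y/2}\right)^2
$$
is nonnegative, and is at least $\frac12$ on $[-1,1]$. Thus
$$
V(P,\delta)\le2\int\chi\Big(\frac{\Phi-P}{\delta}\Big)\varphi\,dx
\le2\int_{-1}^1|I(v/\delta,P,\varphi)|\,dv\lesssim\delta^a .
$$
\end{proof}

The next statement is Theorem 1.1 of \cite{BGZZ}, for polynomial phases, after an affine change of variables.

\begin{Theorem}\label{Stationary}\cite{BGZZ}
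Suppose that $T$ is a real polynomial of degree $\le d$, $R\subset\R^n$ is a box and $\lambda>0$. Then
$$
\Big|\int_Re^{i\lambda T}dx\Big|\le C_{n,d}\,\sup_{c\in\R}|\{x\in R:|T(x)-c|\le\pi/\lambda\}| .
$$
\end{Theorem}

\begin{Lemma}\label{Converse}
Suppose that $\Phi$ is analytic near $Q$, $0<u\le1$, $r>0$, and that $V(P,\delta)\lesssim\delta^u$ whenever $P\in\PP_k$, $\|P\|\le r$ and $0<\delta\le r$. Then $\beta_k\ge u$.
\end{Lemma}

\begin{proof}
Let $Q'\subset Q$ be a cube centered at the origin on which $|\Phi|\le r/4$. Suppose that $\|P\|\le r/4$ and $\delta\le r/4$. If $\{|\Phi-P-c|\le\delta\}$ meets $Q'$, then $\|P+c\|\le r$. Thus
\begin{equation}\label{eqallc}
\sup_{c\in\R}|\{x\in Q':|\Phi-P-c|\le\delta\}|\lesssim\delta^u .
\end{equation}
Suppose that $\varphi$ is supported in the interior of $Q'$. Write $\varphi(x)$ as the integral of $\partial_1\cdots\partial_n\varphi(y)$ over $\{y: y_i\le x_i\text{ for all }i\}$. By Fubini's theorem, it suffices to bound $\int_Re^{i\lambda(\Phi-P)}dx$ uniformly over boxes $R\subset Q'$.

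Fix $\varepsilon>0$ and an integer $d\ge\max\{k,2/\varepsilon\}$. Cut $R$ into $O(\lambda^{n\varepsilon})$ boxes of diameter $\le\lambda^{-\varepsilon}$. On each of these, $\Phi$ differs by $O(\lambda^{-2})$ from a Taylor polynomial of degree $d$. Replacing $\Phi$ by these polynomials changes the integral over $R$ by $O(\lambda^{-1})$. By Theorem \ref{Stationary} and (\ref{eqallc}), each small box then contributes $O(\lambda^{-u})$. Thus $\beta_k\ge u-n\varepsilon$ for every $\varepsilon>0$.
\end{proof}

\section{Reduction to arcs}\label{arcs}

\begin{Lemma}\label{Proxy}
Suppose that $E\subset Y\times Q$ is a subanalytic set, where $Y$ is subanalytic, with fibers $E_y$. Then there is a subanalytic function $W:Y\to[0,1]$ such that
$$
W(y)\le|E_y|\le C_{n,\gamma}\,W(y)^\gamma
$$
for all $y\in Y$ and all $0<\gamma<1$.
\end{Lemma}

\begin{proof}
Suppose that $J$ is an interval of length $\le1$ and $F:J\to[0,1]$ is measurable. Set $w(F)=\sup_{a>0}a\,|\{F\ge a\}|$. For $0<\eta<1$ we have
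\begin{equation}\label{eqweak}
w(F)\le\int_JF\le\int_0^1\min\Big\{1,\frac{w(F)}a\Big\}\,da\le\frac{w(F)^\eta}{1-\eta}.
\end{equation}
Let $F_0$ be the characteristic function of $E$. Let $F_i(y,x_{i+1},\dots,x_n)$ be obtained by applying $w$ to $F_{i-1}$ in the variable $x_i$. These functions take values in $[0,1]$, and are subanalytic by (S1). Set $W=F_n$.

The first inequality in (\ref{eqweak}) gives $W(y)\le|E_y|$. The last one, together with Jensen's inequality, gives by induction on $i$ that
$$
\int F_0\,dx_1\cdots dx_i\le C_{i,\eta}\,F_i^{\,\eta^i}.
$$
Now take $\eta=\gamma^{1/n}$.
\end{proof}

\begin{Proposition}\label{Arc}
Suppose that $\Phi$ is a bounded subanalytic function on $Q$, and $0<u<u'$ with $u'$ rational. Then one of the following holds.
\begin{enumerate}
\item There is $r>0$ such that $V(P,\delta)\lesssim\delta^u$ whenever $P\in\PP_k$, $\|P\|\le r$ and $0<\delta\le r$.
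\item There is an arc $(P_s,\delta_s)$ in $\PP_k\times\R$, analytic at $s=0$, with $P_0=0$ and $\delta_0=0$, such that $\delta_s>0$ and $V(P_s,\delta_s)\ge\delta_s^{u'}$ for all small $s>0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $W(P,\delta)$ be the function given by Lemma \ref{Proxy} for the sets $\{|\Phi-P|\le\delta\}$. The set $\{(P,\delta):\delta>0,\ W(P,\delta)\ge\delta^{u'}\}$ is subanalytic. If $(0,0)$ is in its closure, then 2.\ holds by (S2). Otherwise $W(P,\delta)<\delta^{u'}$ near $(0,0)$, and 1.\ follows by taking $\gamma=u/u'$.
\end{proof}

\section{Averages along an arc}\label{averages}

Throughout this section $\Phi$ is a bounded subanalytic function on $Q$, and $h\ge1$ is a number such that
\begin{equation}\label{eqgrowth}
V(0,\sigma)\lesssim\sigma^{1/h}\quad\text{for all }\sigma>0 .
\end{equation}
We fix an arc $P_s$ in $\PP_k$, analytic at $s=0$, with $P_0=0$. Set $D=s\frac d{ds}$. For small $r>0$ and $0<\delta\le\frac12$, let
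$$
Z=Z(r,\delta)=\{(x,s)\in Q\times[r/2,r]:|\Phi(x)-P_s(x)|\le\delta\}.
$$
We measure subsets of $Z$ with $d\mu=dx\,ds/s$, so that
$$
\mu(Z)=\int_{r/2}^rV(P_s,\delta)\,\frac{ds}s .
$$
Constants may depend on $\Phi$, $h$ and the arc. They do not depend on $r$, $\delta$, or the scales $\sigma$, $\kappa$ and $\varepsilon_j$ which appear below.

\begin{Lemma}\label{Fast}
Fix $j\ge1$ and $c>0$. Suppose that $\sigma\ge\delta$ and $\kappa>0$. Then the set of $(x,s)\in Z$ such that
$$
|P_s(x)|\le\sigma\quad\text{and}\quad|D^jP_s(x)|\ge c\,\delta\kappa^{-j}
$$
has measure $\lesssim\sigma^{1/h}\kappa$.
\end{Lemma}

\begin{proof}
At such a point $|\Phi(x)|\le2\sigma$, so $x$ lies in a set of measure $\lesssim\sigma^{1/h}$. Fix $x$. By (S1), the set of $s\in[r/2,r]$ where the second inequality holds is a union of a bounded number of points and intervals. On each interval apply (V1) to $\Phi(x)-P_s(x)$, as a function of $\log s$. We find that the fiber over $x$ has measure $\lesssim\kappa$ with respect to $ds/s$.
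\end{proof}

We first give the argument which uses only one derivative.

\begin{Proposition}\label{AvDegree}
For small $r$ we have $\mu(Z)\lesssim\delta^{1/(h+k)}$.
\end{Proposition}

\begin{proof}
Set $U=1/(h+k)$. If the arc is identically zero, the result follows from (\ref{eqgrowth}). Otherwise $P_s=s^\alpha(R+O(s))$ with $\alpha\ge1$ and $R\ne0$. Set $\sigma=r^\alpha$. Then $\|P_s\|\approx\|DP_s\|\approx\sigma$ for $s\in[r/2,r]$.

If $\sigma\le\delta^{hU}$, then $|\Phi|\lesssim\delta^{hU}$ on $Z$, and the result follows from (\ref{eqgrowth}). Suppose that $\sigma>\delta^{hU}$, and set $\kappa=\delta^U\sigma^{-1/h}<1$. By Lemma \ref{Fast}, the part of $Z$ where $|DP_s(x)|\ge\delta/\kappa$ has measure $\lesssim\sigma^{1/h}\kappa=\delta^U$. By (V2), the rest of $Z$ has measure
$$
\lesssim\Big(\frac\delta{\kappa\sigma}\Big)^{1/k}=\big(\delta^{1-hU}\kappa^{h-1}\big)^{1/k}\le\delta^U .
$$
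\end{proof}

For the rest of this section we assume that $k=1$. Suppose that the arc is not identically zero. Let $\alpha_1<\dots<\alpha_N$ be the exponents at which the Taylor coefficient of $P_s$ is not in the span of the preceding coefficients, and let $\ell_1,\dots,\ell_N$ be these coefficients. Then $\alpha_1\ge1$, the $\ell_i$ are linearly independent affine functions, $N\le n+1$, and
$$
P_s=\sum_{i=1}^Nf_i(s)\,\ell_i,\qquad f_i(s)=s^{\alpha_i}+O(s^{\alpha_i+1}),
$$
with $f_i$ analytic. Set
\begin{equation}\label{eqrho}
y_i(x)=r^{\alpha_i}\ell_i(x),\qquad\rho(x)=\max_i|y_i(x)| .
\end{equation}
For small $r$ we have $\rho\le1$ on $Q$, and $|P_s(x)|\lesssim\rho(x)$ for $s\in[r/2,r]$.

\begin{Lemma}\label{Box}
There is $c>0$ with the following property. Suppose that $r$ is small, $s\in[r/2,r]$, $\sigma>0$ and $0<\varepsilon_1\le\dots\le\varepsilon_{n+1}$. Let
$$
S=\{x\in Q:\rho(x)\ge\sigma,\ \ |D^jP_s(x)|\le c\,\varepsilon_j\sigma\ \text{ for }1\le j\le n+1\}.
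$$
If $\varepsilon_{n+1}\le1$, then $S$ is empty. In all cases
$|S|\lesssim\prod_{j=1}^n\min\{1,\varepsilon_j\}$.
\end{Lemma}

\begin{proof}
We have
$$
D^jP_s(x)=\sum_{i=1}^Na_{ji}\,y_i(x),\qquad a_{ji}=\alpha_i^j\,(s/r)^{\alpha_i}+O(r).
$$
The $\alpha_i$ are distinct and nonzero, and $\frac12\le s/r\le1$. By Vandermonde's formula, for each $l\le N$ the matrix $(a_{ji})_{1\le i,j\le l}$ has bounded entries and determinant bounded away from zero.

We may assume that $S$ is not empty and that $\varepsilon_1\le1$. Let $l$ be the largest index $\le N$ with $\varepsilon_l\le1$. Inverting the $l\times l$ matrix gives, at a point of $S$,
$$
\max_{i\le l}|y_i|\le C\big(c\,\sigma+\max_{i>l}|y_i|\big),
$$
where $C\ge1$ does not depend on $c$, and an empty maximum is zero. Take $c=1/(2C)$. Since $\rho\ge\sigma$ on $S$, we get $\max_{i>l}|y_i|\ge\sigma/(2C)$. Thus
\begin{equation}\label{eqnext}
l<N\quad\text{and}\quad r^{\alpha_{l+1}}\gtrsim\sigma .
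\end{equation}
In particular $l\le n$ and $\varepsilon_{l+1}>1$. This proves the first assertion. It remains to show that $|S|\lesssim\varepsilon_1\cdots\varepsilon_l$.

Extend each affine function $\ell$ on $\R^n$ to the linear form on $\R^{n+1}$ whose value at $(x_0,x_0x)$ is $x_0\ell(x)$. The set
$$
\widetilde S=\{(x_0,x_0x):\tfrac12\le x_0\le1,\ x\in S\}
$$
lies in a fixed ball, has measure $\approx|S|$, and satisfies $|D^jP_s|\le c\,\varepsilon_j\sigma$. Complete $\ell_1,\dots,\ell_N$ to a fixed system of linear coordinates on $\R^{n+1}$. If all coordinates except the first $l$ are held constant, the map $(\ell_1,\dots,\ell_l)\mapsto(DP_s,\dots,D^lP_s)$ is affine. By (\ref{eqnext}), the absolute value of its determinant is
$$
\gtrsim r^{\alpha_1+\dots+\alpha_l}\ge r^{l\alpha_{l+1}}\gtrsim\sigma^l .
$$
Thus each of these slices of $\widetilde S$ has measure $\lesssim\varepsilon_1\cdots\varepsilon_l$, and the Lemma follows from Fubini's theorem.
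\end{proof}

\begin{Lemma}\label{Numerical}
Suppose that $U=1/H_n(h)$ and $0\le\theta\le U$. Set
$$
e_j(\theta)=1-hU+(h-j)\theta .
$$
Then either $e_{n+1}(\theta)\ge0$, or $e_1(\theta)+\dots+e_m(\theta)\ge U$ for some $m\le n$.
\end{Lemma}

\begin{proof}
For $2\le m\le n+1$ set $\theta_m=2U/(m(m-1))$, so that $\theta_2=U$. By (\ref{eqH}),
$$
e_m(\theta_m)=1-U\Big(h+\frac{2(m-h)}{m(m-1)}\Big)\ge0 .
$$
Thus $e_j(\theta_m)\ge(m-j)\theta_m$ for $j\le m$. Summing over $j$, we see that both $e_1+\dots+e_{m-1}$ and $e_1+\dots+e_m$ are $\ge U$ at $\theta_m$.

For $2\le m\le n$, the affine function $e_1+\dots+e_m$ is therefore $\ge U$ at $\theta_m$ and at $\theta_{m+1}$, and so on the interval between them. The remaining interval is $[0,\theta_{n+1}]$. The affine function $e_{n+1}$ is nonnegative at both of its ends, since $hU\le1$.
\end{proof}

\begin{Proposition}\label{AvLinear}
Suppose that $k=1$. For small $r$ we have
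$$
\mu(Z)\lesssim\delta^{1/H_n(h)}\log(1/\delta).
$$
\end{Proposition}

\begin{proof}
Set $U=1/H_n(h)\le1/h$. By (\ref{eqgrowth}) we may assume that the arc is not identically zero. On the part of $Z$ where $\rho(x)\le2\delta^{hU}$ we have $|\Phi|\lesssim\delta^{hU}$, so this part has measure $\lesssim\delta^U$. The rest of $Z$ is covered by $O(\log(1/\delta))$ sets
$$
Z_\sigma=\{(x,s)\in Z:\sigma\le\rho(x)<2\sigma\},\qquad\delta^{hU}<\sigma\le1 .
$$
It suffices to show that $\mu(Z_\sigma)\lesssim\delta^U$.

Set $\kappa=\delta^U\sigma^{-1/h}$. Then $\kappa=\delta^\theta$ with $0<\theta\le U$. The numbers
$$
\varepsilon_j=\frac{\delta\kappa^{-j}}\sigma=\delta^{1-hU}\kappa^{h-j}=\delta^{e_j(\theta)}
$$
increase with $j$. Let $c$ be the constant of Lemma \ref{Box}. By Lemma \ref{Fast}, the part of $Z_\sigma$ where $|D^jP_s(x)|\ge c\,\delta\kappa^{-j}$ for some $j\le n+1$ has measure $\lesssim\sigma^{1/h}\kappa=\delta^U$.

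For each $s$, the fiber of the remaining part is contained in the set $S$ of Lemma \ref{Box}. If $e_{n+1}(\theta)\ge0$, then $S$ is empty. Otherwise, by Lemma \ref{Numerical}, there is $m\le n$ such that
$$
|S|\lesssim\prod_{j=1}^n\min\{1,\varepsilon_j\}\le\varepsilon_1\cdots\varepsilon_m\le\delta^U .
$$
Integrating over $s$ completes the proof.
\end{proof}

\section{Proof of the Main Theorem}

\begin{Theorem}\label{Volume}
Suppose that $\Phi$ is a bounded subanalytic function on $Q$ which satisfies (\ref{eqgrowth}) with $h\ge1$. Suppose that $U=1/(h+k)$, or that $k=1$ and $U=1/H_n(h)$. Then for every $0<u<U$ there is $r>0$ such that $V(P,\delta)\lesssim\delta^u$ whenever $P\in\PP_k$, $\|P\|\le r$ and $0<\delta\le r$.
\end{Theorem}

\begin{proof}
Choose a rational $u'$ with $u<u'<U$. If the conclusion fails, there is an arc $(P_s,\delta_s)$ as in 2.\ of Proposition \ref{Arc}. For small $r$, let $\delta$ be the maximum of $\delta_s$ on $[r/2,r]$. Since $\delta_s$ is a nonzero convergent power series, $\delta_s\approx\delta$ on this interval. Thus
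$$
\mu(Z(r,\delta))\ge\int_{r/2}^rV(P_s,\delta_s)\,\frac{ds}s\gtrsim\delta^{u'} .
$$
By Proposition \ref{AvDegree} or Proposition \ref{AvLinear}, $\mu(Z(r,\delta))\lesssim\delta^U\log(1/\delta)$. This is a contradiction, since $\delta\to0$ as $r\to0$.
\end{proof}

\begin{Theorem}\label{Main}
Suppose that $\Phi$ is a nonzero real analytic germ at the origin of $\R^n$, with $\Phi(0)=0$ and $\nabla\Phi(0)=0$. Then
$$
1/\beta_1\le H_n(h(\Phi)),\qquad\text{and}\qquad1/\beta_k\le h(\Phi)+k\ \text{ for all }k\ge1 .
$$
\end{Theorem}

\begin{proof}
Suppose that $h>h(\Phi)$. By Lemma \ref{Fejer}, (\ref{eqgrowth}) holds on some cube $Q$ near which $\Phi$ is analytic. Theorem \ref{Volume} and Lemma \ref{Converse} give $\beta_1\ge1/H_n(h)$ and $\beta_k\ge1/(h+k)$. Now let $h$ tend to $h(\Phi)$.
\end{proof}

\begin{Corollary}\label{MainCor}
The three assertions of Corollary \ref{Intro2} hold.
\end{Corollary}

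\begin{proof}
Set $h=h(\Phi)$. For $m\ge2$, the expression $h+\frac{2(m-h)}{m(m-1)}$ is nondecreasing in $h$. At $h=\frac32$ it equals
$$
2-\frac{(m-2)(m-3)}{2m(m-1)}\le2 .
$$
This proves 1.

Suppose that $\beta<1$. Since $4(m-h)(h-1)\le(m-1)^2$, we have $H_n(h)\le h+\frac1{2(h-1)}$. Thus
$$
\beta_1\ge\frac1h-\frac1{2h^2(h-1)}=\beta-\frac{\beta^3}{2(1-\beta)},
$$
which is 2. Finally, $H_n(h)=h$ if $h\ge n+1$, which gives 3.
\end{proof}

\section{Sharpness}\label{sharp}

We will compute oscillation indices with the following standard lemma.

\begin{Lemma}\label{Weighted}
Suppose that the variables $x_i$ have weights $w_i>0$, with sum $w$. Suppose that $\Phi$ is a polynomial all of whose monomials have weight $\ge1$, and that its part $\Phi_0$ of weight 1 has no real critical point other than the origin. Then $I(\lambda,0,\varphi)=O(\lambda^{-w})$ for $\varphi$ supported near the origin. Thus $\beta\ge w$. If $w<1$, then $\beta=w$.
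\end{Lemma}

\begin{proof}
Write $t\circ x=(t^{w_1}x_1,\dots,t^{w_n}x_n)$. Choose $\psi\in C_c^\infty(\R^n-\{0\})$ with $\sum_{l\in{\mathbb Z}}\psi(2^l\circ x)=1$ for $x\ne0$. The polynomials $2^l\Phi(2^{-l}\circ x)$ converge to $\Phi_0$ as $l\to\infty$, so for large $l$ their gradients are bounded away from zero on the support of $\psi$. If the support of $\varphi$ is small, only large $l$ contribute to the integral. After rescaling and integrating by parts, the $l$-th piece is $\lesssim2^{-lw}\min\{1,(2^{-l}\lambda)^{-J}\}$, for any fixed $J>w$. The sum of these bounds is $O(\lambda^{-w})$.

We have $|\Phi|\lesssim\delta$ on the box $\{|x_i|\le\delta^{w_i}\}$. Thus $\min\{\beta,1\}\le w$ by Lemma \ref{Fejer}.
\end{proof}

\begin{Example}\label{Sphere}
The oscillation index is not semicontinuous under linear perturbations in four variables, and the term $k$ in Theorem \ref{Intro4} is optimal.
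\end{Example}

Suppose that $K>k+1$, $x\in\R^d$ and $t\in\R$. Let
$$
\Phi=t^{k+1}+(|x|^2-t)^K .
$$
Give $t$ the weight $\frac1{k+1}$ and each $x_i$ the weight $\frac1{2K}$. Then $\Phi_0=t^{k+1}+|x|^{2K}$, so $\beta\ge\frac1{k+1}+\frac d{2K}$. For small $\tau>0$, the polynomial $P=t^{k+1}-(t-\tau)^{k+1}$ is a small element of $\PP_k$, and
$$
\Phi-P=(t-\tau)^{k+1}+(|x|^2-t)^K .
$$
At a point where $|x|^2=t=\tau$, the functions $t-\tau$ and $|x|^2-t$ are part of a system of coordinates. By Lemma \ref{Fejer}, the oscillation index of $\Phi-P$ at such a point is at most $\frac1{k+1}+\frac1K$, and so is $\beta_k(\Phi)$. The first assertion follows by taking $k=1$ and $d=3$. The second follows by taking $d=2K$, so that $h(\Phi)=1$, and letting $K\to\infty$.

\vskip .1truein
A further term removes the spheres of critical points without improving the uniform decay.

\begin{Theorem}\label{Large}
Suppose that $A>0$ and $0<\varepsilon<\frac12$. Then there is a polynomial $\Phi$ with $\beta_1<\frac12+\varepsilon$, such that $I(\lambda,P,\varphi)=O(\lambda^{-A})$ for every fixed $P\in\PP_1$ and every $\varphi\in C_c^\infty(\R^n)$.
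\end{Theorem}

\begin{proof}
Choose an odd $K\ge3$ with $\frac1K<\frac\varepsilon2$, then $d\ge3$ with $\frac d{2K}\ge A$, and then an even $M>K$ with $\frac{d-2}{2M}<\frac\varepsilon2$. For $(x,t)\in\R^d\times\R$, set
$$
v=|x|^2-t,\qquad\Phi=t^2+v^K+t^Mv .
$$

Fix $P\in\PP_1$. By a partition of unity, it suffices to prove the decay for $\varphi$ supported near a given point $p$. Suppose first that $p=0$. If $P$ is not constant, then $p$ is not a critical point of $\Phi-P$. If $P$ is constant, Lemma \ref{Weighted} applies with $\Phi_0=t^2+|x|^{2K}$, and gives the exponent $\frac12+\frac d{2K}>A$.

Now suppose that $p\ne0$. The Hessian of $\Phi$ in the variables $x$ is the sum of $2(Kv^{K-1}+t^M)$ times the identity and a matrix of rank $\le1$. The coefficient $Kv^{K-1}+t^M$ vanishes only at the origin. Thus the Hessian at $p$ is nondegenerate on a subspace of dimension $d-1$. Stationary phase in these variables \cite{St} gives the exponent $\frac{d-1}2\ge A$.

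For the bound on $\beta_1$, set $\tau=\delta^{1/M}$ and $P=2\tau t-\tau^2$. On the set
$$
\{|t-\tau|\le\delta^{1/2},\ |v|\le\delta^{1/K}\}
$$
we have $|\Phi-P|\lesssim\delta$. This set shrinks to the origin as $\delta\to0$. Since $\delta^{1/K}=o(\tau)$, its measure is $\approx\delta^{1/2}\,\delta^{1/K}\,\tau^{(d-2)/2}$. By Lemma \ref{Fejer},
$$
\beta_1\le\frac12+\frac1K+\frac{d-2}{2M}<\frac12+\varepsilon .
$$
\end{proof}

In the last construction, the box of Lemma \ref{Box} is a Knapp box for the moment curve. The sublevel set is a thin shell inside this box.

\begin{Theorem}\label{Small}
For all large $n$ there is a polynomial $\Phi_n$ in $n$ variables, such that as $n\to\infty$,
$$
\beta(\Phi_n)\sim\frac2n\qquad\text{and}\qquad
\frac{\beta(\Phi_n)-\beta_1(\Phi_n)}{\beta(\Phi_n)^3}\longrightarrow\frac12 .
$$
\end{Theorem}

\beg\begin{proof}
Let $x_1,\dots,x_n$ be the coordinates on $\R^n$, and set $x_0=1$ and $m=n+1$. To a polynomial $p(X)=\sum_{i=0}^nc_iX^i$ associate the affine function $\langle p\rangle=\sum_{i=0}^nc_ix_i$. Set
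$$
t=x_1,\qquad z_j=\sum_{i=0}^j\binom ji(-t)^{j-i}x_i\quad(0\le j\le n).
$$
Then $z_0=1$ and $z_1=0$, and $(t,z_2,\dots,z_n)$ is a polynomial system of coordinates centered at the origin, with Jacobian 1. Expanding $p$ in powers of $X-t$ gives
\begin{equation}\label{eqmoments}
\langle p\rangle=\sum_{j=0}^n\frac{p^{(j)}(t)}{j!}\,z_j .
\end{equation}

Fix an integer $M\ge2n$, an even integer $K\ge2$ and an integer $\nu\ge2$. Set
$$
d_j=2\Big\lfloor\frac M{2j}\Big\rfloor\quad(2\le j\le n),\qquad
\Sigma=\sum_{j=2}^n\frac1{d_j},\qquad q=M\nu,\qquad L=qK .
$$
The $d_j$ are positive and even, and $q/d_j\ge j\nu$. Define
$$
G=\sum_{j=2}^nz_j^{d_j}-t^q,\qquad
\Phi=G^K+\sum_{j=0}^n\binom Lj\,t^{L-j}z_j .
$$

\vskip .1truein
{\bf The oscillation index.} Give $t$ the weight $1/L$ and $z_j$ the weight $q/(d_jL)$. For $j\ge2$ the term $t^{L-j}z_j$ has weight $>1$. Thus $\Phi_0=G^K+t^L$. This is positive away from the origin, so by Euler's identity it has no other critical point. The index $\beta$ does not depend on the choice of coordinates. By Lemma \ref{Weighted},
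\begin{equation}\label{eqind}
\beta=\frac{1+q\Sigma}{qK},
\end{equation}
provided that the right side is less than 1.

\vskip .1truein
{\bf The uniform index.} For small $\tau>0$, let $p$ be the Taylor polynomial of degree $n$ of $X^L$ at $X=\tau$, and set $P=\langle p\rangle$. Since $L>n$, $P$ tends to 0 with $\tau$. Let $R(X)=X^L-p(X)$. By (\ref{eqmoments}),
$$
\Phi-P=G^K+\sum_{j=0}^n\frac{R^{(j)}(t)}{j!}\,z_j .
$$
Set
$$
\delta=\tau^{L+(\nu-1)m},\qquad E=\{|t-\tau|\le\tau^\nu,\ |G|\le\delta^{1/K}\}.
$$
We have $\delta^{1/K}=\tau^{q+(\nu-1)m/K}=o(\tau^q)$. Thus $|z_j|\lesssim\tau^{q/d_j}\le\tau^{j\nu}$ on $E$ for $2\le j\le n$, and $E$ shrinks to the origin as $\tau\to0$. By Taylor's theorem, $|R^{(j)}(t)|\lesssim\tau^{L-m}\tau^{\nu(m-j)}$ on $E$ for $0\le j\le n$. It follows that $|\Phi-P|\lesssim\delta$ on $E$.

The set $\{\sum z_j^{d_j}\le a\}\subset\R^{n-1}$ has measure equal to a positive constant times $a^\Sigma$. Since $t^q\approx\tau^q$ on $E$,
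$$
|E|\approx\tau^\nu\,\tau^{q(\Sigma-1)}\,\delta^{1/K}=\tau^{\nu+q\Sigma+(\nu-1)m/K}.
$$
By Lemma \ref{Fejer},
\begin{equation}\label{equnif}
\min\{\beta_1,1\}\le\frac{\nu+q\Sigma+(\nu-1)m/K}{qK+(\nu-1)m}.
\end{equation}

\vskip .1truein
{\bf The choice of parameters.} As $\nu\to\infty$, the right sides of (\ref{eqind}) and (\ref{equnif}) tend to
$$
b=\frac\Sigma K\qquad\text{and}\qquad b'=\frac{1+M\Sigma+m/K}{MK+m},
$$
and we have
\begin{equation}\label{eqdiff}
b-b'=\frac{mb-1-m/K}{MK+m}.
\end{equation}
For large $n$, take $M=\lceil n^{3/2}\rceil$. Since $M/j-2<d_j\le M/j$, we have $1/d_j=(j/M)(1+O(n^{-1/2}))$, uniformly in $j$. Thus $M\Sigma\sim n^2/2$ and $\Sigma\sim\sqrt n/2$. Let $K$ be an even integer nearest to $m\Sigma/2$. Then as $n\to\infty$,
$$
mb\to2,\qquad\frac mK\to0,\qquad MK+m\sim\frac{n^3}4\sim\frac2{b^3}.
$$
By (\ref{eqdiff}), $(b-b')/b^3\to\frac12$.

Finally, choose $\nu$ so large that the right sides of (\ref{eqind}) and (\ref{equnif}) are within $n^{-4}$ of $b$ and $b'$, and let $\Phi_n$ be the resulting polynomial. Then $\beta\sim2/n$, and the lower limit of $(\beta-\beta_1)/\beta^3$ is at least $\frac12$. The upper limit is at most $\frac12$ by 2.\ of Corollary \ref{Intro2}.
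\end{proof}

\section{Glossary of Notations and Definitions}

$\PP_k$, $I(\lambda,P,\varphi)$, Before Definition \ref{Defbeta}.

$\beta$, $\beta_k$, $h(\Phi)$, Definition \ref{Defbeta}.

$H_n(h)$, Equation (\ref{eqH}).

$Q$, $V(P,\delta)$, subanalytic, Section 4.

$D$, $Z(r,\delta)$, the measure $\mu$, Before Lemma \ref{Fast}.

$y_i$, $\rho$, Equation (\ref{eqrho}).

\begin{thebibliography}{99}

\bibitem{A} {\sc Arnold, V.I.}, Remarks on the stationary phase method and Coxeter numbers, Uspekhi Mat. Nauk 28 (1973), no. 5, 17-44.

\bibitem{AGV} {\sc Arnold, V.I., Gusein-Zade, S.M. and Varchenko, A.N.}, Singularities of differentiable maps II, Birkh\"auser, Boston (1988).

\bibitem{BGZZ} {\sc Basu, S., Guo, S., Zhang, R. and Zorin-Kranich, P.}, A stationary set method for estimating oscillatory integrals, arXiv:2103.08844.

\bibitem{BM} {\sc Bierstone, E. and Milman, P.}, Semianalytic and subanalytic sets, Publ. Math. I.H.E.S. 67 (1988), 5-42.

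\bibitem{BG} {\sc Brudnyi, Yu. and Ganzburg, M.}, On an extremal problem for polynomials in $n$ variables, Math. USSR Izv. 7 (1973), 345-356.

\bibitem{BNW} {\sc Bruna, J., Nagel, A. and Wainger, S.}, Convex hypersurfaces and Fourier transforms, Annals of Math. 127 (1988), 333-365.

\bibitem{CCW} {\sc Carbery, A., Christ, M. and Wright, J.}, Multidimensional van der Corput and sublevel set estimates, J. Amer. Math. Soc. 12 (1999), 981-1015.

\bibitem{DM} {\sc van den Dries, L. and Miller, C.}, Geometric categories and o-minimal structures, Duke Math. J. 84 (1996), 497-540.

\bibitem{D} {\sc Duistermaat, J.J.}, Oscillatory integrals, Lagrange immersions and unfolding of singularities, Comm. Pure Appl. Math. 27 (1974), 207-281.

\bibitem{G1} {\sc Greenblatt, M.}, Maximal averages over hypersurfaces and the Newton polyhedron, J. Funct. Anal. 262 (2012), 2314-2348.

\bibitem{G2} {\sc Greenblatt, M.}, Hyperplane integrability conditions and smoothing for Radon transforms, J. Geom. Anal. 31 (2021).

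\bibitem{IKM} {\sc Ikromov, I.A., Kempe, M. and M\"uller, D.}, Estimates for maximal functions associated with hypersurfaces in $\R^3$ and related problems of harmonic analysis, Acta Math. 204 (2010), 151-271.

\bibitem{IM} {\sc Ikromov, I.A. and M\"uller, D.}, Uniform estimates for the Fourier transform of surface carried measures in $\R^3$ and an application to Fourier restriction, J. Fourier Anal. Appl. 17 (2011), 1292-1332.

\bibitem{K} {\sc Karpushkin, V.N.}, A theorem concerning uniform estimates of oscillatory integrals when the phase is a function of two variables, J. Soviet Math. 35 (1986), 2809-2826.

\bibitem{M} {\sc M\"uller, D.}, Problems of harmonic analysis related to finite type hypersurfaces in $\R^3$, and Newton polyhedra, arXiv:1208.6411.

\bibitem{PSS} {\sc Phong, D.H., Stein, E.M. and Sturm, J.}, On the growth and stability of real-analytic functions, Amer. J. Math. 121 (1999), 519-554.

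\bibitem{St} {\sc Stein, E.M.}, Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals, Princeton University Press (1993).

\bibitem{SW} {\sc Stein, E.M. and Wainger, S.}, The estimation of an integral arising in multiplier transformations, Studia Math. 35 (1970), 101-104.

\bibitem{V} {\sc Varchenko, A.N.}, Newton polyhedra and estimation of oscillating integrals, Funct. Anal. Appl. 10 (1976), 175-196.

\end{thebibliography}

\end{document}
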